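\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\inte}{int}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
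\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}

\title{Higher pseudo-isotopy obstructions of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first Hatcher--Wagoner obstruction is the lowest in a sequence of invariants $\Sigma_j\colon\pi_j\cP(X)\to\Wh_{j+2}(\pi_1X)$ of families of pseudo-isotopies. We prove that for smooth 4-manifolds these invariants are rationally surjective in every degree, without any stabilisation, if $X$ is orientable with finite fundamental group, or if $\pi_1X$ is torsion free and satisfies the Farrell--Jones conjecture. For arbitrary fundamental groups we realise rationally the classes assembled from the positive degree $K$-theory of orientation preserving finite cyclic subgroups. The families are built by replacing a moving circle in $X\times I$ with a knot exterior that carries a circle action.
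\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact smooth manifold with fundamental group $\pi$. Write $\cP(X)$ for the group of \emph{pseudo-isotopies} of $X$, the diffeomorphisms of $X\times I$ that fix $X\times0\cup\partial X\times I$. Hatcher and Wagoner \cite{HW} define an obstruction $\Sigma\colon\pi_0\cP(X)\to\Wh_2(\pi)$ and show that it is surjective when $\dim X\geq5$. Their proof uses the Whitney trick. In dimension 4, Singh \cite{Si} shows that any given element is realised once enough copies of $S^2\times S^2$ are added to $X$.

The same question can be asked of families. Let $\Wh(\pi)$ be the cofibre of the map of spectra $\Sigma^\infty_+B\pi\to K(\Z[\pi])$, and write $\Wh_i(\pi)$ for its homotopy groups. Parametrised Whitehead torsion gives homomorphisms
\[\Sigma_j\colon\pi_j\cP(X)\longrightarrow\Wh_{j+2}(\pi),\qquad j\geq0,\]
of which $\Sigma_0$ is the $K$-theoretic form of $\Sigma$. The usual way to realise values of $\Sigma_j$ is through Igusa's stability theorem \cite{Ig1}, which needs $\dim X$ to be roughly $3j$ or more. Our aim is to realise them in dimension 4, for all $j$, without changing $X$.

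\begin{convention}
Manifolds are smooth, and $X$ is a compact connected 4-manifold with fundamental group $\pi$. Homology has rational coefficients unless we say otherwise. We write $Z_\pi(C)$ for the centraliser of $C$ in $\pi$.
\end{convention}

\begin{mainthm}\label{A}
Suppose that $\pi$ satisfies the $K$-theoretic Farrell--Jones conjecture, and that its elements of finite order preserve orientation. Then the cokernel of
\[\Sigma_j\otimes\Q\colon\pi_j\cP(X)\otimes\Q\longrightarrow\Wh_{j+2}(\pi)\otimes\Q\]
is a quotient of $\bigoplus_C H_{j+3}(Z_\pi(C))\otimes K_{-1}(\Z[C])$. Here $C$ runs over the finite cyclic subgroups whose order has at least two distinct prime factors.

In particular, if $\pi$ is finite or torsion free, then for every $j\geq0$ every element of $\Wh_{j+2}(\pi)$ has a non-zero multiple in the image of $\Sigma_j$.
\end{mainthm}

For $j=0$ we abelianise before tensoring with $\Q$. The Farrell--Jones conjecture is automatic for finite groups, and is known for hyperbolic, CAT(0) and solvable groups among others; see \cite{RV}.

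These targets are large. If $\pi$ is finite and $k\geq1$, the rank of $\Wh_{2k+1}(\pi)$ is the number of irreducible real representations of $\pi$ when $k$ is even, and the number of those of complex type when $k$ is odd. If $\pi$ is torsion free and satisfies the conjecture, then
\[\Wh_{j+2}(\pi)\otimes\Q\cong\bigoplus_{k\geq1}H_{j+1-4k}(\pi).\]
So all of the rational homology of $\pi$ reappears in the homotopy of $\cP(X)$, although $X$ has no homology above degree 4.

For aspherical manifolds we obtain the whole of stable pseudo-isotopy theory, rationally.

\begin{maincor}\label{B}
If $X$ is aspherical and $\pi$ satisfies the $K$-theoretic Farrell--Jones conjecture, then $\cP(X)\to\operatorname{colim}_n\cP(X\times I^n)$ is surjective on all rational homotopy groups.
\end{maincor}

This applies to $T^4$, to products of aspherical surfaces, and to closed real and complex hyperbolic 4-manifolds. Both results follow from a theorem that assumes nothing about $\pi$. Let $\cJ(X)=\Diff(X\times I,\partial(X\times I))\subset\cP(X)$ be the group of \emph{inertial} pseudo-isotopies.

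\begin{mainthm}\label{C}
Let $C\leq\pi$ be a finite cyclic subgroup that preserves orientation, let $j\geq0$, and let $p+q=j+2$ with $q\geq1$. Then $\Sigma_j(\pi_j\cJ(X)\otimes\Q)$ contains the image of the assembly map
\[\alpha\colon H_p(Z_\pi(C))\otimes K_q(\Z[C])\longrightarrow\Wh_{j+2}(\pi)\otimes\Q.\]
\end{mainthm}

To prove this we take a family of embedded circles in $X\times I$ and replace their tubular neighbourhoods by the exterior of a fixed 3-knot. The exterior has a circle action, so the family may be a non-trivial circle bundle. The torsion of the result is measured by the powers of the Euler class of that bundle.

We therefore need families of embedded circles over bases of arbitrarily large dimension, far beyond what general position provides. The next theorem supplies them. The subscript $hS^1$ denotes homotopy orbits, $L$ denotes the free loop space, and the subscript $\gamma$ selects the components where the circle represents $\gamma$.

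\begin{mainthm}\label{D}
Let $M$ be a connected manifold of dimension $d\geq4$, and let $\gamma\in\pi_1M$ have finite order and preserve orientation. Then
\[\Emb_\gamma(S^1\times D^{d-1},\inte M)_{hS^1}\longrightarrow(L_\gamma B\pi_1M)_{hS^1}\]
is surjective on rational homology.
\end{mainthm}

For example, for every $k$ there is a family of embedded circles in $\R^4$ whose Euler class has rationally non-zero $k$th power. Theorem \ref{D} is an embedded analogue of Goodwillie's theorem that the periodic homology of a free loop space depends only on the fundamental group \cite{Go}.

The closest earlier constructions are Hatcher's disc bundles, described in \cite{Ig3}, and their extension to cyclic groups by Goodwillie, Igusa and Ohrt \cite{GIO}. In both, the fibre dimension grows with $j$. We detect our classes by the method of \cite{GIO}. Krannich and Randal-Williams \cite{KRW} and Goodwillie, Krannich and Kupers \cite{GKK} go beyond Igusa's range for discs and for highly connected manifolds, in degrees that are still bounded in terms of the dimension. Krannich and Kupers \cite{KK} study the parallel problem for Pontryagin classes in a fixed dimension. In dimension 4, Kupers and Powell \cite{KP} study the realisation of classical Whitehead torsion, and Galvin and Nonino \cite{GN} that of the topological Hatcher--Wagoner invariants.

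Our results are rational. They do not decide whether $\Sigma$ is integrally surjective, and they say nothing about the $\Z_2$ part of the second obstruction, which is left open in \cite{Si}. Since our families are inertial, they give new homotopy classes of diffeomorphisms of $X\times I$, but not of $X$ itself.

\section{Background}

\subsection{The torsion of a family}

Let $E_0$ and $E_1$ be smooth bundles of compact manifolds over a finite complex $B$, with a reference map $E_1\to B\pi$. Let $f\colon E_0\to E_1$ be a map over $B$ which is an isomorphism on the $\Z[\pi]$-homology of each fibre. The chain complexes of the fibres of $E_i$ define a map $B\to\Omega^\infty K(\Z[\pi])$. The index theorem of Dwyer, Weiss and Williams \cite[Theorem 8.5]{DWW} lifts this map to $\Omega^\infty\Sigma^\infty_+B\pi$. Since $f$ identifies the two maps, the two lifts differ by a map
\[\tau(f)\colon B\longrightarrow\Omega^{\infty+1}\Wh(\pi).\]
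It induces $\tau(f)_*\colon H_i(B)\to\Wh_{i+1}(\pi)\otimes\Q$. When $B$ is a point it is the classical Whitehead torsion.

The index theorem is natural in $B$, natural for maps of reference spaces over $B$, and additive for splittings along hypersurfaces \cite{RS}. This gives the following standard properties.
\begin{enumerate}
\item[(T1)] Torsion is homotopy invariant, and natural in $B$ and in $\pi$.
\item[(T2)] We have $\tau(gf)=\tau(g)+\tau(f)$, and bundle isomorphisms have zero torsion.
\item[(T3)] Suppose that $E_i=E_i'\cup E''$, glued along a bundle of hypersurfaces, and that $f=f'\cup\id$, where $\tau(f')$ is defined. Then $\tau(f)=\tau(f')$.
\item[(T4)] Let $G,C\leq\pi$ be commuting subgroups. Suppose that $f$ has reference space $BC$, and let $g\colon B'\to BG$ be a map from a finite complex. Give $\id_{B'}\times f$ the reference map through $BG\times BC\to B\pi$. Then
\[\tau(\id_{B'}\times f)_*(z\times y)=\alpha(g_*z\otimes\tau(f)_*y),\]
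where $\alpha\colon H_p(G)\otimes\Wh_q(C)\to\Wh_{p+q}(\pi)\otimes\Q$ is the assembly map.
\end{enumerate}

For a bundle $W\to B$ of $h$-cobordisms on $X$, let $\tau(W)$ be the torsion of the inclusion of a collar of $X\times B$. Applying this to the bundle over $S^{j+1}$ clutched by an element of $\pi_j\cP(X)$ defines $\Sigma_j$.

Let $\cH(-)$ be the stable $h$-cobordism space. It is a homotopy functor, and $\Omega\cH(X)\simeq\operatorname{colim}_n\cP(X\times I^n)$.

\begin{theorem}[{Waldhausen \cite{Wa,WJR}; see \cite[Part III]{DWW}}]\label{wald}
The invariant $\tau(W)$ depends only on the classifying map $B\to\cH(X)\to\cH(B\pi)$. It induces isomorphisms $\pi_i\cH(B\pi)\otimes\Q\cong\Wh_{i+1}(\pi)\otimes\Q$, natural in $\pi$.
\end{theorem}

\subsection{Igusa--Klein torsion}

We use a second invariant, only to prove linear independence. Let $E\to B$ be a smooth bundle of compact orientable manifolds over a compact manifold, and let $\chi$ be a flat unitary line bundle on $E$. If $\pi_1B$ acts unipotently on the $\chi$-twisted homology of the fibre, there are classes $t_k(E;\chi)\in H^{2k}(B;\R)$ for $k\geq1$. We need the following facts from \cite{Ig2} and \cite[Sections 1, 2 and 4.2]{GIO}.
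\begin{enumerate}
\item[(I1)] The class $t_k$ is natural in $B$, and is unchanged when $E$ is replaced by a linear disc bundle over $E$. For bundles glued along part of their boundaries, $t_k(E\cup E')=t_k(E)+t_k(E')-t_k(E\cap E')$ whenever all the terms are defined.
\item[(I2)] For bundles of $h$-cobordisms, $t_k$ is pulled back from a class on $\cH(B\pi)$, which is natural in the pair $(\pi,\chi)$.
\item[(I3)] Let $P\to B$ be a circle bundle with Euler class $e$. Let $C$ be finite cyclic, let $P\to BC$ send the fibre to a generator $\gamma$, and let $\chi$ be a character of $C$. Then
\[t_k(P;\chi)=-L_{k+1}(\chi(\gamma))\frac{e^k}{k!},\qquad L_{k+1}(\zeta)=\operatorname{Re}\Big(i^{-k}\sum_{r\geq1}\frac{\zeta^r}{r^{k+1}}\Big).\]
\item[(I4)] The matrix $(L_{k+1}(\chi(\gamma)))$, indexed by all characters $\chi$ and all elements $\gamma$ of $C$, has rank $\dim\Wh_{2k+1}(C)\otimes\Q$.
\end{enumerate}

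\subsection{Free loop spaces}

A homotopy orbit space for a circle action has an Euler class $u\in H^2$. Call a sequence $y_r\in H_{i+2r}$, $r\geq0$, \emph{compatible} if $u\cap y_{r+1}=y_r$ for all $r$.

\begin{theorem}[{Goodwillie \cite[IV.2 and V.1]{Go}}]\label{good}
Let $Z$ be a connected space with fundamental group $\Gamma$. Every compatible sequence in $H_*((LB\Gamma)_{hS^1})$ is the image of a compatible sequence in $H_*((LZ)_{hS^1})$.
\end{theorem}

Goodwillie proves that $Z\to B\Gamma$ induces an isomorphism on the periodic homology of the loop spaces. The form above follows because periodic homology surjects onto the group of compatible sequences, by the Milnor sequence.

\subsection{Embedding calculus}

Let $M$ be a manifold without boundary of dimension $d\geq4$, let $S$ be a circle, and let $\iota\colon S\to M$ be an immersion. Let $U\subset S$ be open with finitely many components. Write $\overline{\Emb}(U)$ for the homotopy fibre of $\Emb(U,M)\to\Imm(U,M)$ over $\iota|_U$, and $\mathcal G(U)$ for the fibre of the augmentation $C_*(\overline{\Emb}(U);\Q)\to\Q$. Manifold calculus \cite{We1} gives a tower of approximations $T_r\mathcal G$, with $T_0\mathcal G\simeq0$.

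\begin{theorem}[Weiss \cite{We1,We2}]\label{weiss}\leavevmode
\begin{enumerate}
\item The connectivity of $\mathcal G(S)\to T_r\mathcal G(S)$ tends to infinity with $r$, with a bound that depends only on $d$.
\item The fibre of $T_r\mathcal G(S)\to T_{r-1}\mathcal G(S)$ is the complex of compactly supported cochains on the unordered configuration space $\Conf_r(S)$, with coefficients in a local system of rational chain complexes.
\end{enumerate}
\end{theorem}

Part (1) is the convergence theorem of \cite{We2}, whose hypothesis here is $d>2\dim S+1$. It rests on \cite{GK}, and places no condition on $\pi_1M$. In (2), the coefficient at a configuration is the total fibre of $\mathcal G$ on the cube of neighbourhoods of its subsets. These constructions are natural in $(S,\iota)$, also in families; see \cite{BW}.

\section{A knot exterior with a circle action}\label{knot}

Fix distinct odd primes $a$ and $b$, and put $m=ab$. Write $C_l\subset S^1$ for the group of $l$th roots of unity. Let $C_m\cong C_a\times C_b$ act coordinatewise on $V=\mathbb C^2$, with unit disc $D(V)$. We use the cyclotomic polynomial
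\[\Phi_m(x)=\frac{(1-x^{ab})(1-x)}{(1-x^a)(1-x^b)},\]
which satisfies $\Phi_m(1)=1$.

\begin{lemma}\label{N}
There is a compact oriented 5-manifold $N$ with a $C_m$-action, and an equivariant decomposition $\partial N=D(V)\cup F$ along $\partial D(V)$, with the following properties.
\begin{enumerate}
\item Both $N$ and $F$ are simply connected.
\item Their reduced integral homology is free and concentrated in degree 2.
\item A generator of $C_m$ has characteristic polynomial $\Phi_m$ on $H_2(N)$ and $\Phi_m^2$ on $H_2(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_m$ act on $S^5\subset V\oplus\mathbb C$, trivially on the last coordinate, and consider the join
\[K=C_a*C_b*S^0\subset S^1*S^1*S^1=S^5.\]
This is the suspension of a complete bipartite graph, the usual spine of the fibre of the $(a,b)$ torus knot. So $K$ is homotopy equivalent to a wedge of 2-spheres, and $H_2(K;\Z)=\widetilde H_0(C_a;\Z)\otimes\widetilde H_0(C_b;\Z)$ has characteristic polynomial $\Phi_m$.

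The complex $K$ is a subcomplex of an invariant triangulation of $S^5$. Let $N$ be a small invariant smooth regular neighbourhood of it. As $K$ has codimension 3, the boundary $\partial N\simeq N\setminus K$ is connected and simply connected. There is an equivariant exact sequence
\[0\to H^2(N;\Z)\to H_2(\partial N;\Z)\to H_2(N;\Z)\to0,\]
so the middle term has characteristic polynomial $\Phi_m^2$.

The last circle of the join is fixed, meets $K$, and is not contained in $N$. Hence $\partial N$ has a fixed point. The tangent representation of $S^5$ there is $V\oplus\R$, so that of $\partial N$ is $V$. Take $D(V)$ to be an invariant disc about this point.
\end{proof}

For a $C_m$-space $A$ put $\widehat A=S^1\times_{C_m}A$. This is a mapping torus with a circle action. Define
\[T=\widehat{D(V)}\cong S^1\times D^4,\qquad Y=\widehat F.\]
Then $\partial T=\partial Y$ as $S^1$-manifolds. We call $S^1/C_m\times0\subset T$ the \emph{core}. As $D(V)$ is convex, there is an equivariant retraction $N\to D(V)$. It induces $S^1$-maps $\widehat N\to T$ and $\varphi\colon Y\to T$, and $\varphi$ is the identity on the boundary.

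\begin{lemma}\label{acyclic}
Suppose that $T\to B\pi$ sends the core to an element $\gamma$ of finite order $n$ prime to $m$. Then $\widehat N\to T$ and $\varphi\colon Y\to T$ are isomorphisms on $\Z[\pi]$-homology.
\end{lemma}

\begin{proof}
Let $A$ be $N$ or $F$, and let $h$ be the monodromy of $\widehat A$. By the Wang sequence it suffices to show that $1-\gamma\otimes h$ is invertible on $\Z[\pi]\otimes H_2(A;\Z)$. It divides $1-1\otimes h^n$. Since $h^n$ also generates $C_m$, the determinant of $1-h^n$ on $H_2(A;\Z)$ is a power of $\Phi_m(1)=1$.
\end{proof}

\begin{lemma}\label{inverse}
Embed $T$ in the interior of $X\times I$, with core of finite order prime to $m$, and let $W_0=((X\times I)\setminus\inte T)\cup Y$. Then $\id\cup\varphi\colon W_0\to X\times I$ is a homotopy equivalence, so $W_0$ is an $h$-cobordism from $X$ to $X$. There is another such $h$-cobordism $W_1$ with $W_0\cup_XW_1$ diffeomorphic to $X\times I$ relative to the boundary.
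\end{lemma}

\begin{proof}
Attach $\widehat N$ to $(X\times I)\times[0,1]$ along $T\times1$. The result is a cobordism $U$ from $X\times I$ to $W_0$, relative to the boundary. It has a retraction onto $X\times I$ that restricts to $\id\cup\varphi$ on $W_0$.

The projections of $\partial T$, $T$, $Y$ and $\widehat N$ to the core are isomorphisms on fundamental groups. By van Kampen's theorem, Mayer--Vietoris and Lemma \ref{acyclic}, both $U\to X\times I$ and $W_0\to X\times I$ are homotopy equivalences. Hence $U$ is a 6-dimensional $h$-cobordism.

In this dimension there is an $h$-cobordism $U'$ on $X\times I$, relative to the boundary, with the opposite Whitehead torsion. Let $W_1$ be its far end. Gluing $U$ and $U'$ side by side along $X\times[0,1]$ gives an $s$-cobordism from $X\times I$ to $W_0\cup_XW_1$. The $s$-cobordism theorem completes the proof.
\end{proof}

\section{Families of embedded circles}\label{circles}

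We need a twisted form of Theorem \ref{D}. In this section $M$ is a connected manifold without boundary of dimension $d\geq4$, with fundamental group $\pi$. We allow any $m\geq1$ and any orientation preserving orthogonal representation $V$ of $C_m$ of dimension $d-1$. Put $T=S^1\times_{C_m}D(V)$, and consider
\[\cE=\Emb(T,M)_{hS^1}\longrightarrow\cI=\Imm(T,M)_{hS^1}\longrightarrow\cL(\pi)=\Map(T,B\pi)_{hS^1}.\]
Each of these spaces carries a principal circle bundle $Q$. The cores form the circle bundle $P=Q/C_m$, and we let $u$ be the Euler class of $P$. A subscript $\gamma$ selects the components where the core represents $\gamma$.

\begin{theorem}\label{twisted}
If $\gamma\in\pi$ has finite order and preserves orientation, then $H_*(\cE_\gamma)\to H_*(\cL_\gamma(\pi))$ is surjective.
\end{theorem}

Theorem \ref{D} is the case $m=1$.

\subsection{Circles in $B\pi$}

The fibre of $\cL_\gamma(\pi)\to BS^1$ is $BZ_\pi(\gamma)$. So for a finite cyclic group $C$ and $\gamma\in C$ we have $H^*(\cL_\gamma(C))=\Q[u]$. Let $z_k(\gamma)\in H_{2k}(\cL_\gamma(C))$ be dual to $u^k$.

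If $C\leq\pi$ commutes with a subgroup $G$, multiplication gives a map
\begin{equation}\label{kappa}
\kappa\colon BG\times\cL_\gamma(C)\longrightarrow\cL_\gamma(\pi)
\end{equation}
over $BS^1$. Take $C=\langle\gamma\rangle$ and $G=Z_\pi(\gamma)$. On fibres, $\kappa$ is induced by the surjection $G\times C\to G$, which has finite kernel. So in this case $\kappa$ is a rational homology isomorphism. It follows that every class in $H_*(\cL_\gamma(\pi))$ is the first term of a compatible sequence.

\subsection{Immersed circles}

\begin{lemma}\label{imm}
Under the hypotheses of Theorem \ref{twisted}, every compatible sequence in $H_*(\cL_\gamma(\pi))$ lifts to a compatible sequence in $H_*(\cI_\gamma)$.
\end{lemma}

\begin{proof}
Let $\Fr(M)$ be the space of linear isomorphisms from $\R\oplus V$ to tangent spaces of $M$. The group $C_m$ acts freely on it. By Smale--Hirsch theory, the derivative along the core is an $S^1$-equivariant weak equivalence
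\[\Imm(T,M)\longrightarrow\Map^{C_m}(S^1,\Fr(M)).\]

If $C_m$ acts freely on a space $A$, then $C_m\subset S^1$ acts freely on $\Map^{C_m}(S^1,A)$. The quotient is the space of those loops $S^1/C_m\to A/C_m$ whose holonomy is the standard generator. Apply this to $\Fr(M)$ and to $B\pi\times EC_m$. It identifies $\cI\to\cL(\pi)$ with the restriction, to a union of components, of
\[(LZ)_{hS^1}\longrightarrow(LB(\pi\times C_m))_{hS^1},\qquad Z=\Fr(M)/C_m.\]
The space $\cL_\gamma(\pi)$ becomes the component of $g=(\gamma,e^{2\pi i/m})$.

The homotopy fibre of $Z\to M\times BC_m$ is $\mathrm{GL}_d(\R)$. Choose a component of $Z$, with fundamental group $\Gamma$. Then $\Gamma\to\pi\times C_m$ has kernel of order at most 2. Its image is $\pi^+\times C_m$, where $\pi^+$ is the orientation preserving subgroup. So $g$ has a lift $\tilde g\in\Gamma$.

The map from the centraliser of $\tilde g$ to that of $g$ has finite kernel and image of finite index. Hence $(L_{\tilde g}B\Gamma)_{hS^1}\to\cL_\gamma(\pi)$ is a rational homology equivalence onto a finite cover of $\cL_\gamma(\pi)$. The transfer of a finite cover commutes with $u\cap-$, so the given sequence lifts to $(L_{\tilde g}B\Gamma)_{hS^1}$. Lift it again by Theorem \ref{good}, and keep the summand lying over $\tilde g$.
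\end{proof}

\subsection{Removing double points}

The obstruction to making a family of circles embedded is filtered by configurations of points on the circle. The circle rotates any non-empty configuration with finite stabiliser, and this makes the obstruction nilpotent under $u$.

\begin{proposition}\label{emb}
For each $i$ there is an $r$ such that $u^r\cap H_{i+2r}(\cI)$ lies in the image of $H_i(\cE)\to H_i(\cI)$.
\end{proposition}

\begin{proof}
A point $y\in\cI$ determines a circle $P_y$ with an immersion into $M$. By the tubular neighbourhood theorem, restriction to the core identifies the homotopy fibre of $\cE\to\cI$ over $y$ with $\overline{\Emb}(P_y)$.

As $y$ varies, $\mathcal G(P_y)$ and $T_r\mathcal G(P_y)$ form local systems of chain complexes on $\cI$, that is, parametrised $H\Q$-modules. Denote them by $\mathcal G$ and $\mathcal T_r$. There is an exact sequence
\begin{equation}\label{les}
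H_i(\cE)\longrightarrow H_i(\cI)\xrightarrow{\ \partial\ }H_{i-1}(\cI;\mathcal G),
\end{equation}
whose maps commute with $u\cap-$.

We claim that $u^r$ annihilates $H_*(\cI;\mathcal T_r)$. For $r\geq1$ let $q\colon\Conf_r(P)\to\cI$ be the bundle with fibres $\Conf_r(P_y)$. An unordered $r$-tuple of points of $P_y$ has a well defined product in $P_y^{\otimes r}$. Hence $q^*P^{\otimes r}$ has a section, and $q^*u=0$ rationally.

By Theorem \ref{weiss}(2), the fibre of $\mathcal T_r\to\mathcal T_{r-1}$ has the form $q_!\mathcal N$, where $q_!$ takes compactly supported cochains along the fibres. By the projection formula, $u$ acts on $q_!\mathcal N$ through the action of $q^*u$ on $\mathcal N$. So $u$ annihilates $H_*(\cI;q_!\mathcal N)$. As $\mathcal T_0\simeq0$, the claim follows by induction.

By Theorem \ref{weiss}(1), we may choose $r$ so that the fibre of $\mathcal G\to\mathcal T_r$ has no homology below degree $i$ at any point of $\cI$. Then
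\[H_{i-1}(\cI;\mathcal G)\longrightarrow H_{i-1}(\cI;\mathcal T_r)\]
is injective. For $x\in H_{i+2r}(\cI)$, the claim shows that this map kills $\partial(u^r\cap x)=u^r\cap\partial x$. Hence $\partial(u^r\cap x)=0$, and \eqref{les} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}]
Extend a given class in $H_i(\cL_\gamma(\pi))$ to a compatible sequence. By Lemma \ref{imm} this lifts to a compatible sequence $(y_r)$ in $H_*(\cI_\gamma)$. Since $y_0=u^r\cap y_r$ for every $r$, Proposition \ref{emb} lifts $y_0$ to $H_i(\cE_\gamma)$.
\end{proof}

\section{Realisation theorem for $\Wh_*(\pi)$}

We return to the $m$, $V$, $T$ and $Y$ of Section \ref{knot}, and apply Section \ref{circles} with $M$ the interior of $X\times I$.

\subsection{From homology to homotopy}

The space $B\cJ(X)$ classifies bundles with fibre $X\times I$ and trivialised boundary. Their torsion defines a homomorphism $\tau_*\colon H_i(B\cJ(X))\to\Wh_{i+1}(\pi)\otimes\Q$. Its composite with the Hurewicz map is $\Sigma_{i-1}$.

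\begin{lemma}\label{hur}
Let $i>0$ and $y\in H_i(B\cJ(X))$. There is a class $\beta\in\pi_iB\cJ(X)\otimes\Q$ with $\Sigma_{i-1}(\beta)=\tau_*(y)$. If $X$ is orientable and $i=2k$, we may also arrange that every $t_k(-;\chi)$ takes the same value on $\beta$ and $y$.
\end{lemma}

\begin{proof}
Stacking in the $I$ direction makes $B\cJ(X)$ a connected, homotopy associative $H$-space. By Milnor and Moore \cite[Appendix]{MM}, its rational homology is generated as an algebra by the Hurewicz image. So $y$ is the sum of a Hurewicz class $\beta$ and products of classes of positive degree.

Both $\tau$ and $t_k$ are additive under stacking, by (T2), (T3) and (I1). They therefore vanish on such products.
\end{proof}

\subsection{Construction of the families}\label{construction}

Let $\gamma\in\pi$ have finite order prime to $m$. For a principal circle bundle $Q$, the map $\varphi$ induces a map of bundles
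\[\varphi_Q\colon Y_Q=Q\times_{C_m}F\longrightarrow T_Q=Q\times_{C_m}D(V).\]
Over $\cL_\gamma(\pi)$ the bundle $T_Q$ has a tautological map to $B\pi$. By Lemma \ref{acyclic}, the torsion of $\varphi_Q$ is defined over every finite complex mapping to $\cL_\gamma(\pi)$. By (T1) we obtain a homomorphism
\[\omega_{a,b}=\tau(\varphi_Q)_*\colon H_i(\cL_\gamma(\pi))\longrightarrow\Wh_{i+1}(\pi)\otimes\Q.\]
It does not involve $X$, and it is natural in the pair $(\pi,\gamma)$.

\begin{proposition}\label{real}
If $\gamma$ preserves orientation and $i>0$, then the image of $\omega_{a,b}$ lies in $\Sigma_{i-1}(\pi_{i-1}\cJ(X)\otimes\Q)$.
\end{proposition}

\begin{proof}
Let $z\in H_i(\cL_\gamma(\pi))$. By Theorem \ref{twisted} and Thom's representability theorem, there is a closed oriented $i$-manifold $B$ and a map $B\to\cE_\gamma$ such that $[B]$ has image $sz$ for some integer $s\neq0$. After smoothing, this map is a principal circle bundle $Q\to B$ together with a fibrewise embedding $T_Q\subset X\times I\times B$. Define
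\begin{equation}\label{W}
W=\big((X\times I\times B)\setminus\inte T_Q\big)\cup Y_Q.
\end{equation}
By Lemma \ref{inverse} this is a bundle of $h$-cobordisms from $X$ to $X$, with trivialised boundary.

The collar inclusion into $W$, followed by $\id\cup\varphi_Q\colon W\to X\times I\times B$, is homotopic to the identity. So (T2) and (T3) give
\[\tau(W)_*[B]=-\tau(\varphi_Q)_*[B]=-s\,\omega_{a,b}(z).\]

Over each component of $B$, stack $W$ with the constant bundle whose fibre is the $W_1$ of Lemma \ref{inverse}. This changes neither $\tau_*$ in positive degrees nor $t_k$. The new bundle has fibre $X\times I$, so it is classified by a map $B\to B\cJ(X)$. Apply Lemma \ref{hur} to the image of $-[B]/s$.
\end{proof}

\subsection{Calculation for cyclic groups}

\begin{proposition}\label{cyclic}
Let $C$ be cyclic of finite order $n$, and let $k\geq0$. The classes $\omega_{a,b}(z_k(\gamma))$ span $\Wh_{2k+1}(C)\otimes\Q$, as $\gamma$ runs over $C$ and $a,b$ run over distinct odd primes not dividing $n$.
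\end{proposition}

\begin{proof}
\textbf{Case 1:} $k=0$. Here $\omega_{a,b}(z_0(\gamma))$ is the Whitehead torsion of $\varphi\colon Y\to T$. By Lemma \ref{N} and the formula for the torsion of a mapping torus, it is $\pm2[\Phi_{ab}(\gamma)]$.

Fix $a$, and let $b$ run over primes representing each element of $(\Z/n)^\times$ once. Let $f$ be the order of this group. A character with $\chi(\gamma)=\zeta\neq1$ sends $\prod_b\Phi_{ab}(\gamma)^{-1}$ to
\[\Big(\frac{1-\zeta^a}{1-\zeta}\Big)^{f},\]
and a character with $\chi(\gamma)=1$ sends it to $1$. So this product is the Bass cyclic unit associated to $\gamma$ and $a$. By Dirichlet's theorem $a$ may lie in any invertible residue class. The Bass units span $\Wh_1(C)\otimes\Q$ by \cite{Ba}.

\textbf{Case 2:} $k\geq1$. Choose $a\equiv b\equiv1\pmod n$. By Theorem \ref{wald} and (I2), each character $\chi$ gives a homomorphism $R_\chi\colon\Wh_{2k+1}(C)\otimes\Q\to\R$, which evaluates $t_k(-;\chi)$. We show that
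\begin{equation}\label{value}
R_\chi\big(\omega_{a,b}(z_k(\gamma))\big)=\frac{2}{k!}(1-a^{-k})(1-b^{-k})\,L_{k+1}(\chi(\gamma)).
\end{equation}
The proposition then follows from (I4).

By naturality we may assume that $\gamma$ generates $C$. Choose any orientable 4-manifold $X$ with fundamental group $C$, and form the bundle $W\to B$ of \eqref{W} for $z=z_k(\gamma)$. Then $\langle u^k,[B]\rangle=s$. By Lemma \ref{hur} and the proof of Proposition \ref{real}, the left hand side of \eqref{value} is $-\langle t_k(W;\chi),[B]\rangle/s$.

For a compact oriented $C_m$-manifold $A$ write $t(A)=t_k(Q\times_{C_m}A;\chi)$, with $\chi$ pulled back from $P$. We check that this is defined. If $\chi\neq1$, then $\chi(\gamma)$ is not an $m$th root of unity, so the fibre $\widehat A$ is acyclic. If $\chi=1$, then the monodromy is trivial, since the structure group $S^1$ is connected.

By the exact sequence of a pair, the complement of $T_Q$ in $X\times I\times B$ also has unipotent monodromy. Applying additivity to $W$ and to the trivial bundle now gives
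\[t_k(W;\chi)=t(F)-t(D(V)).\]

We claim that $t(A)$ is linear in the equivariant Euler characteristic $[A]$ in the Burnside ring of $C_m$. Take an equivariant handle decomposition of $A$. Each orbit of handles is a linear disc bundle over an orbit. Its attaching region is a linear disc bundle over an orientable $C_m$-manifold of smaller dimension. The claim follows from (I1), by induction on the dimension and on the number of handles.

Since $C_m$ is cyclic, the Lefschetz formula shows that $[A]$ is determined by the virtual representation $\sum(-1)^iH_i(A)$. So Lemma \ref{N} gives
\[[F]-[D(V)]=2\big([C_m/1]-[C_m/C_a]-[C_m/C_b]+[C_m/C_m]\big).\]
The orbit $C_m/C_l$ gives the circle bundle $Q/C_l$. Its Euler class is $(l/m)u$, and its fibre maps to $\gamma^{m/l}=\gamma$. By (I3),
\[t_k(W;\chi)=-\frac{2}{k!}\big((ab)^{-k}-b^{-k}-a^{-k}+1\big)L_{k+1}(\chi(\gamma))\,u^k,\]
which proves \eqref{value}.
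\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{C}]
For $q\geq1$ we have $K_q(\Z[C])\otimes\Q=\Wh_q(C)\otimes\Q$. This vanishes for even $q$ by Borel's calculation; see \cite[Section 1.3]{GIO}. So let $q=2k+1$.

By Proposition \ref{cyclic} it suffices to realise $\alpha(z\otimes\omega_{a,b}(z_k(\gamma)))$ for $z\in H_p(Z_\pi(C))$ and $\gamma\in C$. Take $G=Z_\pi(C)$ in \eqref{kappa}. By (T4),
\[\alpha\big(z\otimes\omega_{a,b}(z_k(\gamma))\big)=\omega_{a,b}\big(\kappa_*(z\times z_k(\gamma))\big).\]
The class $\kappa_*(z\times z_k(\gamma))$ has degree $p+2k=j+1>0$, so Proposition \ref{real} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The Farrell--Jones conjecture implies that $K_{j+2}(\Z[\pi])\otimes\Q$ is spanned by the images of the assembly maps from $H_p(Z_\pi(C))\otimes K_q(\Z[C])$, where $C$ is finite cyclic, $p+q=j+2$ and $q\geq-1$; see \cite[Section 1]{LRRV}. The map $H_*(\pi)\to K_*(\Z[\pi])\otimes\Q$ is injective, by Waldhausen's splitting of $A$-theory. So the same images span $\Wh_{j+2}(\pi)\otimes\Q$.

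The terms with $q\geq1$ are realised by Theorem \ref{C}. Since $K_0(\Z[C])\otimes\Q$ is spanned by the free module, the terms with $q=0$ factor through $H_*(\pi)$ and vanish in $\Wh_*(\pi)\otimes\Q$. This leaves $q=-1$ and $p=j+3$. The group $K_{-1}(\Z[C])$ vanishes when $C$ is trivial or has prime power order \cite{Ca}, which proves the first statement.

If $\pi$ is torsion free, no subgroups $C$ remain. If $\pi$ is finite, then $H_{j+3}(Z_\pi(C))=0$ for every $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The group $\pi$ is torsion free and $\cH(X)\simeq\cH(B\pi)$. Combine Theorems \ref{A} and \ref{wald}.
\end{proof}

\begin{remark}
Theorem \ref{A} is false in dimension 3. By the Smale conjecture \cite{Ha}, a bundle of trivial $h$-cobordisms on $D^3$ is a $D^4$-bundle with trivial boundary. Capping it off gives an $S^4$-bundle with the same classes $t_k$. For closed even dimensional fibres these are multiples of Miller--Morita--Mumford classes \cite{Ig3}. The latter vanish here, because the vertical tangent bundle is trivial over both discs. So $\Sigma_{4k-1}\otimes\Q$ is zero for $D^3$, although its target $K_{4k+1}(\Z)\otimes\Q$ is non-zero for every $k\geq1$.
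\end{remark}

\end{document}
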